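\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\renewenvironment{proof}[1][Proof]{\noindent{\bf #1.}\ }{\hfill{\bf Q.E.D.}\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\lb}{\lambda}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}

\title{Orthogonal polynomials for lemniscate potentials without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the strong asymptotics and the limiting zero distribution of the polynomials $p_n$ orthogonal with respect to
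$$e^{-N|P(\lb)|^2}dA(\lb),\qquad \lb\in\C,$$
where $P$ is a polynomial of arbitrary degree $s$ in general position and $n,N\to\infty$ proportionally. This was known for the symmetric polynomial $P=\lb^s-t$. The support of the eigenvalues of the associated normal matrix model is a filled lemniscate, and we allow any number of components between $1$ and $s$. The logarithmic potential of the zeros is given by a shortest path problem for broken lines through the critical points of $P$. The theorem on zeros requires a non-vanishing condition. We verify it for $\lb^s-t$, and for almost every $P$ when $n+1$ is coprime to $s$. For prime $s$ and almost every $P$, the limit is thereby found in every residue class of $n$ modulo $s$.

The proof uses a convergent expansion of the reproducing kernel into waves diffracted at the critical points.
\end{abstract}

\tableofcontents

\section{Introduction}

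Given a potential $W:\C\to\mathbb R$ that grows fast enough and a parameter $N>0$, let $p_n$ be the monic polynomials defined by
\begin{equation}\label{op}
\int_\C p_n(\lb)\overline{p_m(\lb)}\,e^{-NW(\lb)}dA(\lb)=h_n\delta_{nm},\qquad \deg p_n=n,
\end{equation}
where $dA$ is Lebesgue measure. The polynomial $p_n$ is the expected characteristic polynomial in the normal matrix model, whose eigenvalues have a density proportional to
$\prod_{i<j}|\lb_i-\lb_j|^2\prod_je^{-NW(\lb_j)}$.
When $n,N\to\infty$ with $n/N\to T$, the eigenvalues are distributed according to a weighted equilibrium measure $\mu^*$ \cite{HM,ST}, whose support $D$ is called the droplet.

For real analytic potentials and simply connected droplets with smooth boundary, Hedenmalm and Wennman \cite{HW} found the asymptotics of $p_n$ outside $D$ and near $\partial D$. The zeros, however, lie in the interior of $D$, where the weighted polynomial is exponentially small, and they have been located only for special potentials. Examples are the Gaussian potential with one or two macroscopic point charges \cite{BBLM,KKL} and its monomial deformations \cite{BK,KL}.

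Balogh, Grava and Merzi \cite{BGM} treated $W=|\lb^s-t|^2$, both when $D$ is connected and when it has $s$ components. They used the $\mathbb Z_s$-symmetry to reduce \eqref{op} to a Gaussian weight with one point charge, and then to a $2\times2$ Riemann--Hilbert problem. The one-charge weight was analysed further in \cite{LY17}, the transition between the two regimes in \cite{BEG,BLY}, and the free energy in \cite{Byun}. The closest result to ours is that of Lee and Yang \cite{LY23}. They considered the Gaussian weight with finitely many point charges of fixed strength inside the droplet, which is then a disc, and showed that in generic position the zeros accumulate on a multiple Szeg\H o curve.

Here we consider
\begin{equation}\label{W}
W(\lb)=|P(\lb)|^2,\qquad P\text{ monic of degree }s\ge2,
\end{equation}
with no symmetry assumed. The reduction of \cite{BGM} is then unavailable, and the limiting curve is in general not the preimage under $P$ of any curve (Remark~\ref{remcubic}). To our knowledge, the zero distribution for \eqref{W} was not known for any $P$ with two or more distinct critical points.

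\subsection{Statement of results}

We use the scaling of \cite{BGM}: $n=ks+l$ with $0\le l\le s-1$ fixed, and $NT=n-l$. The dilation of $\lb$ by $(T/s)^{1/(2s)}$ preserves the class \eqref{W} and reduces everything to $T=s$. Thus from now on
\[
n=Ns+l,\qquad r=l+1,\qquad N\in\mathbb N,\quad N\to\infty .
\]
The droplet is $D=\{|P|\le1\}$, and $d\mu^*=(\pi s)^{-1}|P'|^2dA$ on $D$. We write $D^\circ=\{|P|<1\}$ and $\Omega=\hat\C\setminus D$.

For a critical point $c$ of $P$, let $a_c=P(c)$, let $m_c\ge2$ be the local degree, and fix a local coordinate $\eta_c=(P-a_c)^{1/m_c}$. Put $m_*=\max m_c$. We assume throughout:
\begin{itemize}
\item[(A)] The values $a_c$ are distinct, $|a_c|\ne0,1$, and no three points of $\{0\}\cup\{a_c\}$ are collinear.
\end{itemize}
A point is \emph{inner} if it lies in $D^\circ$ and \emph{outer} if it lies in $\Omega$. The droplet has $1+\sum_{c\text{ outer}}(m_c-1)$ components.

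A \emph{segment} is an arc that $P$ maps bijectively onto a straight segment. Two points are joined by at most one segment, since otherwise $P$ would map the boundary of a bounded domain into a line. If $y$ is joined to $c$ by a segment, $\eta_c(y)$ is defined by continuation along it.

Let $u=P(x)\ne0$. If the segment from $x$ lying over $[u,1/\bar u]$ contains no critical point, its other end $x^*$ is called the \emph{reflection} of $x$. A critical point $c$ has $m_c$ reflections $c^*$, namely the ends of the $m_c$ segments from $c$ over $[a_c,1/\bar a_c]$. Let $\cS\subset D^\circ$ be the finite set consisting of the inner critical points and the reflections of the outer ones. Set
\[
\phi(\rho)=\rho^2-1-2\log\rho\ \ge0,\qquad \phi(0)=+\infty .
\]

\begin{definition}
A \emph{chain} from $x\in D^\circ$ is a sequence $\gamma=(x_0,\dots,x_p)$, $p\ge0$, in which $x_0=x$, the points $x_1,\dots,x_p$ are critical, and consecutive points are distinct and joined by a segment. It is \emph{trivial} if $p=0$. We put
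\[
b_i=P(x_i),\qquad \Lambda(\gamma)=\sum_{i=1}^p|b_i-b_{i-1}|^2 .
\]
The chain is \emph{admissible}, with \emph{cost} $S(\gamma)$, in the following two cases:
\[
S(\gamma)=\begin{cases}
\Lambda(\gamma)+\phi(|b_p|)&\text{if all its points are inner},\\
\Lambda(\gamma)-\phi(|b_p|)&\text{if only $x_p$ is outer and }|b_{p-1}b_p|\le1 .
\end{cases}
\]
The least cost of an admissible chain from $x$ is denoted by $V(x)$, and the chains attaining it are called \emph{optimal}.
\end{definition}

Removing a loop lowers the cost, so this is a minimum over finitely many chains. It is finite also at a zero of $P$, which is joined by a segment to at least one critical point. Define
\begin{equation}\label{U}
U=\tfrac12\left(|P|^2-1-V\right)\ \text{ in }D^\circ,\qquad U=\log|P|\ \text{ elsewhere}.
\end{equation}
Let $\cC$ be the closure of the set of points of $D^\circ\setminus\cS$ that have more than one optimal chain.

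The residue class of $n$ enters through an extremal problem. Let $d\omega=(2\pi is)^{-1}dP/P$ on $\partial D$; this is the harmonic measure of $\Omega$ at infinity. For $1\le r\le s-1$, let $H$ be the unique minimiser in the Hardy space $H^2(\Omega)$ for
\begin{equation}\label{ext}
E=\min\Big\{\int_{\partial D}|H|^2d\omega\ :\ H(\lb)=\lb^{-r}(1+O(1/\lb))\text{ at }\infty\Big\}.
\end{equation}
If $D$ is connected, then $H=P^{-r/s}$ and $E=1$.

\begin{definition}
For a critical point $c$ and $1\le q\le m_c-1$, put
\[
\sigma_{c,q}=\begin{cases}
\sum_{c^*}H(c^*)\,\eta_c(c^*)^{-m_c-q}&\text{if $c$ is inner},\\
\text{the coefficient of $\eta_c^q$ in the Taylor series of $H$ at $c$}&\text{if $c$ is outer}.
\end{cases}
\]
The point $c$ is \emph{active} if some $\sigma_{c,q}$ is non-zero, and $q_c$ is then the least such $q$.
\end{definition}

By discrete Fourier inversion, an inner critical point is active unless $H$ takes the same value at all its reflections. Let $\nu(p_n)$ be the normalised zero counting measure of $p_n$.

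\begin{theorem}\label{thmzeros}
If $l=s-1$, then $p_n=P'P^N/s$. Let $0\le l\le s-2$. Assume {\rm(A)}, that all critical points are active, and that
\begin{itemize}
\item[\rm(B)] each inner critical point has only one optimal chain.
\end{itemize}
Then the zeros of $p_n$ stay bounded, they accumulate only on $\cC$ and at finitely many further points, and
\[
\nu(p_n)\longrightarrow\nu=\frac1{2\pi s}\Delta U\qquad\text{weak-star}.
\]
The support of the probability measure $\nu$ is $\cC$. The set $P(\cC)$ is contained in finitely many straight lines and Szeg\H o-type curves $|ue^{-\bar a_cu}|=\mathrm{const}$.
\end{theorem}

Off $\cC$, the derivative $2\partial_uU$ with respect to $u=P(x)$ is one of $1/u$, $\bar a_c$. On an arc of $\cC$ separating two such values $\zeta_1,\zeta_2$, one therefore has $d\nu=(2\pi s)^{-1}|\zeta_1-\zeta_2||du|$. By \eqref{U}, the measures $\nu$ and $\mu^*$ have the same logarithmic potential outside $D$.

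\begin{proposition}\label{propgen}
\begin{itemize}
\item[\rm(i)] For $P=\lb^s-t$ with $|t|\ne0,1$, the hypotheses of Theorem~\ref{thmzeros} hold for all $0\le l\le s-2$.
\item[\rm(ii)] If {\rm(A)} holds, $D$ is connected and $\gcd(r,s)=1$, then all critical points are active.
\item[\rm(iii)] In the space of all monic polynomials of degree $s$ there is an open set of full measure on which the hypotheses of Theorem~\ref{thmzeros} hold for every $r$ coprime to $s$.
\end{itemize}
\end{proposition}

\begin{remark}\rm
For $P=\lb^s-t$ with $t>0$, the only chains are $(x)$ and $(x,0)$. The curve $\cC$ is
\[
\big|(\lb^s-t)e^{t\lb^s}\big|=\begin{cases}t,&|\lb^s-t|\le t,\quad\ \ \ t<1,\\ t^{-1}e^{t^2-1},&|\lb^s-t|\le1/t,\quad t>1.\end{cases}
\]
We thus recover the curve and the limiting measure in the main theorem of \cite{BGM}.
\end{remark}

\begin{remark}\label{remcubic}\rm
Let $P$ be a cubic with inner critical points $c_1,c_2$ and critical values $|a_1|>|a_2|$. Then
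\[
V(c_1)=\phi(|a_1|),\qquad V(c_2)=\min\{\phi(|a_2|),\ |a_1-a_2|^2+\phi(|a_1|)\}.
\]
The curve $\cC$ passes through $c_1$. It avoids the other point of $P^{-1}(a_1)$, where only the trivial chain is optimal. Hence $\cC$ is not a preimage under $P$.
\end{remark}

\noindent{\bf Strong asymptotics.} Theorem~\ref{thmzeros} follows from pointwise formulas for $p_n$. Wherever $x\in D$ has a reflection, put
\begin{equation}\label{F}
F(x)=\frac{P'(x)\overline{H(x^*)}}{sE}.
\end{equation}
By Lemma~\ref{lemH}, $F$ continues analytically to $\Omega\setminus\{\infty\}$. If $D$ is connected, $F=P'P^{r/s}/s$. For points $y,y'$ joined to $c$ by segments, put
\[
\cD^q_c(y,y')=-\frac{\big(N^{1/m_c}\,\eta_c(y)\,\overline{\eta_c(y')}\big)^{-m_c-q}}{m_c\,\Gamma(-q/m_c)} .
\]
Let $\gamma$ be a non-trivial admissible chain from $x$ that ends at an active point $c$. With $a=b_p$, $b=b_{p-1}$, $m=m_c$ and $q=q_c$, define
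\begin{multline}\label{A}
\cA_\gamma(x)=-\frac{P'(x)}{sE}\,
\frac{\overline{\sigma_{c,q}}\ \Theta}{\Gamma(-q/m)\big(N^{1/m}\eta_c(x_{p-1})\big)^{m+q}}\\
\times\prod_{i=1}^pe^{N\bar b_i(b_{i-1}-b_i)}\prod_{i=1}^{p-1}\cD^1_{x_i}(x_{i-1},x_{i+1}),
\end{multline}
where, with the principal branch of the power,
\[
\Theta=\begin{cases}
a^{N-1}/m&\text{if $c$ is inner},\\[1mm]
\sqrt{2\pi N}\,e^{N(|a|^2-1)}\,\bar a^{-N}\Big(\dfrac{b-a}{b-1/\bar a}\Big)^{1+q/m}&\text{if $c$ is outer}.
\end{cases}
\]
Up to a power of $N$, the size of $\cA_\gamma$ is $\exp\frac N2(|P|^2-1-S(\gamma))$.

\begin{theorem}\label{thmstrong}
Assume {\rm(A)} and let $0\le l\le s-2$.
\begin{itemize}
\item[\rm(1)] One has $h_n=\dfrac{\pi\Gamma(N)}{sEN^N}\big(1+O(N^{-1})\big)$. For some $\delta>0$, uniformly on $\{|P|\ge1-\delta\}$,
\[
p_n(\lb)=P(\lb)^{N-1}\Big(F(\lb)+O\big(N^{-1}(1+|\lb|)^{s+l}\big)\Big).
\]
\item[\rm(2)] Let $x_\circ\in D^\circ\setminus\cS$, and suppose that its non-trivial optimal chains end at active points. These chains remain admissible when their initial point $x$ moves in a small neighbourhood of $x_\circ$, and uniformly there
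\begin{equation}\label{strong}
p_n(x)=\sum_\gamma\cA_\gamma(x)\big(1+O(N^{-1/m_*})\big)+P(x)^{N-1}\big(F(x)+O(N^{-1})\big).
\end{equation}
The sum runs over these chains. The last term is present only if the trivial chain is optimal at $x_\circ$.
\end{itemize}
\end{theorem}

Formula \eqref{strong} holds on $\cC\setminus\cS$ as well as off $\cC$, and it does not need (B). We do not give local formulas at the points of $\cS$; for $\lb^s-t$ these are in \cite{BGM}. Nor do we determine the zero distribution when a critical point is inactive, which for $\gcd(r,s)>1$ can happen on an open set of polynomials.

The proof does not use a matrix Riemann--Hilbert problem, and it draws on several earlier ideas. Extremal problems such as \eqref{ext} go back to Widom \cite{Widom}. Correcting a quasi-polynomial by H\"ormander's estimate follows \cite{HW}. The Cauchy transform \eqref{psi} is an entry of the $\bar\partial$-problem of Its and Takhtajan \cite{IT}. Chains of singular points, and a potential that is a maximum of $\log|u|$ and affine functions, appear in \cite{LY23} for point charges in the plane. Sums over broken diffracted paths originate with Sommerfeld \cite{Som} and are used for Aharonov--Bohm vortices by \v S\v tov\'\i\v cek, see \cite{KS}. Our contribution is an exact expansion of this kind for the weight $e^{-N|P|^2}$, together with a choice of contours that turns $L^2$ information near $\partial D$ into relative asymptotics in the interior.

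The remaining sections are as follows.
\begin{itemize}
\item Section~\ref{sec2} gives the asymptotics of $p_n$ in norm, and those of its Cauchy transform.
\item Section~\ref{sec3} writes $p_n(x)$ exactly as a sum of integrals indexed by chains.
\item Section~\ref{sec4} evaluates these integrals and proves Theorem~\ref{thmstrong}.
\item Section~\ref{sec5} proves Theorem~\ref{thmzeros} and Proposition~\ref{propgen}.
\end{itemize}

\section{The associated extremal problem}\label{sec2}

Until Section~\ref{sec5} we take $0\le l\le s-2$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(e^{-N|P|^2}dA)$. Away from the critical points we use $v=P(y)$ as a local coordinate on the $y$-plane, so that $dA(v)=|P'|^2dA(y)$. We fix a zero $z$ of $P$.

\subsection{The extremal function}

\begin{lemma}\label{lemH}
The function $H$ is analytic on $\overline\Omega$. The function $\tilde H(y)=\overline{H(y^*)}$, defined near $\partial D$, continues meromorphically to $\Omega$. Moreover, $P'\tilde H$ has no finite poles and $\tilde H\sim E\lb^r$ at infinity.

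Conversely, a competitor in \eqref{ext} that is analytic on $\overline\Omega$ is the minimiser if its $\tilde H$ continues to $\Omega$ with $P'\tilde H$ free of finite poles and $\tilde H=O(\lb^r)$.
\end{lemma}

\begin{proof}
The minimiser is characterised by $\oint_{\partial D}g\bar H\,dP/P=0$ for all $g\in H^2(\Omega)$ with $g=O(\lb^{-r-1})$. This gives the converse, by Cauchy's theorem.

Take $g=(\lb-z)^{-r}(\lb-y)^{-1}$ with $y\in D^\circ$. Then the Cauchy integral of $(\lb-z)^{-r}\bar HP'/P$ vanishes in $D^\circ$. Hence this function is the boundary value of an element of $H^2(\Omega)$ that vanishes at infinity. So $\bar H=\tilde H$ on $\partial D$, where $P'\tilde H$ is analytic in $\Omega\setminus\{\infty\}$ and $\tilde H=O(\lb^r)$.

The functions $H+\tilde H$ and $i(H-\tilde H)$ are of class $H^2$ near the analytic curves $\partial D$ and are real on them. By the reflection principle they continue across $\partial D$, and $\tilde H(y)=\overline{H(y^*)}$. Finally, $E=\oint H\tilde H\,d\omega$ is the leading coefficient of $\tilde H$, by the residue at infinity.
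\end{proof}

In particular $F=P'\tilde H/(sE)\sim\lb^{s+l}$, so $FP^{N-1}\sim\lb^n$.

\subsection{Asymptotics in norm}

We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hor}: if $\varphi$ is subharmonic on $\C$, the equation $\bar\partial w=g$ has a solution with
\begin{equation}\label{hor}
\int|w|^2e^{-\varphi}(1+|\lb|^2)^{-2}dA\le\int|g|^2e^{-\varphi}dA,
\end{equation}
provided the right-hand side is finite.

Let $\chi$ be a smooth function that equals $1$ near $1$ and is supported in a sufficiently small neighbourhood of $1$. Put
\[
\Phi=\chi(|P|)FP^{N-1},\qquad \tau_N=\frac{\Gamma(N)}{sEN^N}\asymp N^{-1/2}e^{-N}.
\]

\begin{proposition}\label{propL2}
One has $h_n=\pi\tau_N(1+O(N^{-1}))$ and $\|p_n-\Phi\|=O(N^{-1}\tau_N^{1/2})$.
\end{proposition}

\begin{proof}
We have $|v|^{2N}e^{-N|v|^2}=e^{-N-N\phi(|v|)}$. Laplace's method in $|v|$ therefore gives
\begin{equation}\label{norms}
\|\Phi\|^2=\pi\tau_N(1+O(N^{-1})),\qquad\|P^N\|^2=O(\tau_N).
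\end{equation}

\emph{A polynomial close to $\Phi$.} Let $\Phi_0$ equal $\Phi$ in $D$ and $FP^{N-1}$ outside $D$. Then $\bar\partial\Phi_0$ is supported in $\{|P|\le\rho\}$ for some $\rho<1$. Let $\check W=|P|^2$ on this set and $\check W=\rho^2(1+\log(|P|^2/\rho^2))$ outside it. This function is subharmonic and satisfies $\check W\le|P|^2$.

Solve $\bar\partial w=\bar\partial\Phi_0$ by \eqref{hor} with $\varphi=N\check W$. Near infinity $w$ is analytic, and \eqref{hor} allows only powers $\lb^j$ with $j<\rho^2Ns+1$ in its Laurent series. So for large $N$, the function $\pi_n=\Phi_0-w$ is a monic polynomial of degree $n$. Since $(1+|\lb|^2)^2e^{-N|P|^2}\le Ce^{-N\check W}$, we get $\|w\|^2=O(e^{-N-N\phi(\rho)})$. Hence $\|\pi_n-\Phi\|/\|\Phi\|$ is exponentially small.

\emph{Approximate orthogonality.} Let $g$ be a polynomial of degree less than $n$ and let $f=g/P'$. Write $\chi H(y^*)=\chi H(y)+(1-|v|^2)\xi(y)$, where $\xi$ is smooth and supported near $\partial D$. Then
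\[
sE\langle g,\Phi\rangle=\int f\,\bar v^{N-1}\big(\chi H+(1-|v|^2)\xi\big)e^{-N|v|^2}dA(v).
\]
On each level curve of $|v|$, the integral of the first term is a multiple of $\oint gP^{-N}H\,d\lb$. This vanishes, since the integrand is $O(\lb^{-2})$ at infinity. In the second term we use
\[
N(1-|v|^2)\bar v^{N-1}e^{-N|v|^2}=\partial_{\bar v}\big(\bar v^Ne^{-N|v|^2}\big)
\]
and integrate by parts. By \eqref{norms}, this gives $|\langle g,\Phi\rangle|\le CN^{-1}\tau_N^{1/2}\|g\|$.

Now take $g=\pi_n-p_n$. Then $\|g\|^2=\langle g,\pi_n\rangle\le CN^{-1}\tau_N^{1/2}\|g\|$, and both claims follow.
\end{proof}

\subsection{The Cauchy transform}

Define the smooth function
\begin{equation}\label{psi}
\psi(y)=\frac1\pi\int\frac{\overline{p_n(\lb)}\,e^{-N|P(\lb)|^2}}{y-\lb}\,dA(\lb).
\end{equation}
From now on $f=p_n/P'$, so that $\partial_{\bar v}\psi=\bar fe^{-N|v|^2}$.

\begin{proposition}\label{proppsi}
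On bounded sets, $P^N\psi=O(Ne^{-N})$. On compact subsets of $\Omega\setminus\{\infty\}$,
\[
\psi=\tau_NP^{-N}\big(H+O(N^{-1})\big).
\]
\end{proposition}

\begin{proof}
The quotient $(P(y)^N-P(\lb)^N)/(y-\lb)$ has degree $Ns-1<n$ in $\lb$. By orthogonality,
\[
P(y)^N\psi(y)=\frac1\pi\int\frac{P^N\,\overline{p_n}\,e^{-N|P|^2}}{y-\lb}\,dA(\lb).
\]
The mean value inequality on discs of radius $1/N$ gives $|p_n|e^{-N|P|^2/2}\le CNh_n^{1/2}$ on bounded sets. So the numerator is $O(Ne^{-N-N\phi(|P|)/2})$ there. We use this bound on a small disc around $y$, and the Cauchy--Schwarz inequality with \eqref{norms} outside it. This proves the first claim.

If $y$ lies in a compact subset of $\Omega\setminus\{\infty\}$, the contribution of the disc is exponentially small compared with $\tau_N$. Choose $\chi$ so that $\Phi$ vanishes on all these discs. Outside the disc, Proposition~\ref{propL2} lets us replace $p_n$ by $\Phi$ with an error $O(\tau_N/N)$. What remains is
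\[
\frac1{\pi sE}\int\frac{v\,\chi\,H(\lb^*)}{P'(\lb)(y-\lb)}\,|v|^{2N-2}e^{-N|v|^2}dA(v),\qquad v=P(\lb).
\]
By Laplace's method in $|v|$, this equals
\[
\tau_N\Big(\frac1{2\pi i}\oint_{\partial D}\frac{H(\lb)\,d\lb}{y-\lb}+O(N^{-1})\Big).
\]
The last integral is $H(y)$, because $H(\infty)=0$.
\end{proof}

\section{Expansion over chains}\label{sec3}

Fix $x_\circ\in D^\circ\setminus\cS$ and a small disc $\cU$ around it. Let $x\in\cU$ be \emph{regular}, which means that $u=P(x)$ is not a critical value and lies on no line through two critical values. We consider all chains from $x$, admissible or not. Their steps satisfy $|b_i-b_{i-1}|\ge d_0$ for some $d_0>0$ independent of $x$. All constants below are independent of $N$, of the chain, and of the regular point $x\in\cU$.

\subsection{Cones and shadows}

Let $\gamma$ be a chain. If it is non-trivial, $\gamma^-$ denotes the chain obtained by deleting its last point, and we abbreviate
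\[
c=x_p,\quad m=m_c,\quad a=b_p,\quad b=b_{p-1},\quad d=|a-b|,\quad v_t=a+t\,\frac{a-b}{d}\quad(t\ge0).
\]
The \emph{cone} of $\gamma$ is the $\eta$-plane, with the projection $v=a+\eta^m$ and apex $\eta=0$. The cone of the trivial chain is the $v$-plane with apex $u$.

Lift each ray from the apex to a path from $x_p$, and stop if the path meets a critical point. The region $X_\gamma$ swept out in this way is identified with the cone minus finitely many radial slits. There is one slit behind each critical point joined to $x_p$ by a segment, that is, one for each extension of $\gamma$ by one point.

Write $\eta_c(x_{p-1})=d^{1/m}e^{i\vartheta/m}$. The two banks of the slit of $X_{\gamma^-}$ behind $c$ are the rays
\[
L_\pm:\quad\eta_c=t^{1/m}e^{i(\vartheta\pm\pi)/m},\qquad t>0 .
\]
Both lie over the ray $v_t$. By (A) and the regularity of $x$ they meet no critical point, so they lie in $X_\gamma$. Let $L_\gamma$ be the contour that comes in along $L_-$ and leaves along $L_+$. The region $X_{\gamma^-}$ lies on its right.

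For $0\le q\le m-1$ and $|\arg(\zeta e^{-i\vartheta/m})|<\pi/(2m)$, one has
\begin{equation}\label{hankel}
\frac1{2\pi i}\int_{L_\gamma}\eta^q\,e^{N\bar\zeta^m(v-a)}\,dv=\frac{(N^{1/m}\bar\zeta)^{-m-q}}{\Gamma(-q/m)} .
\end{equation}
To see this, put $v-a=-te^{i\vartheta}$ and use $\Gamma(1+q/m)\sin(\pi q/m)=-\pi/\Gamma(-q/m)$. For $q=0$ both sides vanish.

\subsection{The diffracted waves}

On the cone of $\gamma$ we define
\[
w_\gamma=\kappa_\gamma\,e^{N\bar b_p(v-b_p)}B_\gamma,\qquad\kappa_\gamma=\prod_{i=1}^pe^{N\bar b_{i-1}(b_i-b_{i-1})},
\]
where $B_\gamma=1$ for the trivial chain and, recursively,
\begin{equation}\label{B}
B_\gamma(\eta)=\frac1{m\eta^{m-1}}\,\frac1{2\pi i}\int_{L_\gamma}\frac{B_{\gamma^-}(v')\,e^{N(\bar b-\bar a)(v'-a)}}{\eta'-\eta}\,dv' .
\end{equation}
On both rays of $L_\gamma$, the function $B_{\gamma^-}$ is evaluated on the slit behind $c$ in its own cone. Since $dv'=m\eta'^{m-1}d\eta'$, the Sokhotski--Plemelj formula gives
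\begin{equation}\label{jump}
(w_\gamma)_{\rm left}-(w_\gamma)_{\rm right}=w_{\gamma^-}\qquad\text{on }L_\gamma .
\end{equation}
Completing the squares, we also find
\begin{equation}\label{mod}
e^{N|u|^2}|w_\gamma|=|B_\gamma|\exp\tfrac N2\big(|u|^2+|v|^2-\Lambda(\gamma)-|v-b_p|^2\big).
\end{equation}

\begin{lemma}\label{lemB}
For every non-trivial chain,
\begin{equation}\label{Bbound}
|B_\gamma|\le C^p\,|\eta|^{1-m}(1+|\eta|)^{-1}.
\end{equation}
For fixed $p$, uniformly for $y$ away from the apex,
\begin{align}
B_\gamma(y)&=B_{\gamma^-}(c)\Big(\sum_{q=1}^{m-1}\cD^q_c(y,x_{p-1})+O(N^{-2})\Big),\label{Bexp}\\
B_{\gamma^-}(c)&=\big(1+O(N^{-1/m_*})\big)\prod_{i=1}^{p-1}\cD^1_{x_i}(x_{i+1},x_{i-1}).\label{Bprod}
\end{align}
\end{lemma}

\begin{proof}
\emph{One step.} Let $0<\epsilon\le\pi/3$. Suppose that $B_{\gamma^-}$ continues analytically from the slit behind $c$ to
\[
\Sigma=\{|v-a|<\epsilon\}\cup\Big\{\Big|\arg\frac{v-a}{a-b}\Big|<\epsilon\Big\},
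\]
and is bounded by $M$ there. Consider either of the two sectors into which $L_\gamma$ divides the cone. Rotate both rays away from it by the angle $3\epsilon/4$; angles are measured in the variable $v$. This continues $B_\gamma$ to the sector widened by $\epsilon/2$ on each side.

For $\eta$ in the widened sector and $|v'-a|=t$, we have $|\eta'-\eta|\ge C^{-1}(t^{1/m}+|\eta|)$, and the exponential in \eqref{B} has modulus at most $e^{-Ndt/2}$. Hence
\[
|B_\gamma|\le CM|\eta|^{1-m}(1+|\eta|)^{-1}.
\]
Next insert in \eqref{B}
\[
B_{\gamma^-}(v')=B_{\gamma^-}(c)+O(Mt),\qquad
\frac1{\eta'-\eta}=-\sum_{q=0}^{m-1}\frac{\eta'^q}{\eta^{q+1}}+\frac{\eta'^m}{\eta^m(\eta'-\eta)},
\]
and apply \eqref{hankel} with $\zeta=\eta_c(x_{p-1})$. Away from the apex this yields
\begin{equation}\label{onestep}
B_\gamma=B_{\gamma^-}(c)\sum_{q=1}^{m-1}\cD^q_c(\cdot,x_{p-1})+O(MN^{-2}).
\end{equation}

\emph{Induction.} For $p=1$ we have $B_{\gamma^-}=1$ and may take $\epsilon=\pi/3$. So for chains with one step, the estimates persist after continuation through the angle $\pi/6$ across $L_\pm$.

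For $p\ge2$ we take one small fixed $\epsilon$. In the cone of $\gamma^-$, the set $\Sigma$ stays at distance at least $d_0/2$ from the apex and subtends an angle $O(\epsilon)$. If $p=2$, the continuation just obtained covers $\Sigma$. If $p\ge3$, the set $\Sigma$ avoids $L_{\gamma^-}$, because by (A) the directions of $b_p-b_{p-1}$ and $b_{p-1}-b_{p-2}$ are different and belong to a fixed finite set. This proves \eqref{Bbound}.

The term $q=1$ dominates in \eqref{onestep} and does not vanish. So, inductively, $M=O(|B_{\gamma^-}(c)|)$ for fixed $p$. This gives \eqref{Bexp} and \eqref{Bprod}.
\end{proof}

The number of chains with $p$ steps grows at most exponentially in $p$, and $\Lambda(\gamma)\ge pd_0^2$. By \eqref{mod} and \eqref{Bbound}, all sums over chains below converge absolutely for large $N$.

\subsection{The reproducing formula}

\begin{proposition}\label{proprep}
For large $N$,
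\begin{equation}\label{rep}
\overline{f(x)}=\frac N\pi\,e^{N|u|^2}\sum_\gamma\int_{X_\gamma}w_\gamma\,\bar f\,e^{-N|v|^2}dA(v).
\end{equation}
\end{proposition}

\begin{proof}
On the cone of $\gamma$ put
\[
G_\gamma(y)=-\int_y^\infty w_\gamma(v')\,e^{-N\bar vv'}dv',
\]
where the path is the ray from $y$ pointing away from the apex. At distance $t$ along it, the exponential factors have decayed by $e^{-N|v-b_p|t}$. Off $L_\gamma$, Cauchy's theorem lets us keep the far part of the path fixed while $y$ varies locally. Therefore $\partial_vG_\gamma=w_\gamma e^{-N|v|^2}$.

Let $G=\sum_\gamma G_\gamma\mathbf 1_{X_\gamma}$. For $y\in L_\gamma$, the paths defining $G_\gamma$ and $G_{\gamma^-}$ coincide. By \eqref{jump}, the jump of $G_\gamma$ across $L_\gamma$ therefore cancels that of $G_{\gamma^-}\mathbf 1_{X_{\gamma^-}}$. So $G$ is continuous and piecewise smooth away from $x$ and the critical points.

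By \eqref{Bbound}, $G$ has at most logarithmic singularities at the critical points. At infinity it is $O(e^{-N|v|^2+CN|v|})$. Its singularity at $x$ comes from the trivial chain, for which
\[
G_{(x)}=-\frac{e^{N\bar u(v-u)-N|v|^2}}{N(\bar v-\bar u)} .
\]
Apply Stokes' theorem to the form $G\,\overline{f\,dv}=G\,\overline{p_n\,dy}$. Neither the critical points nor infinity contribute. Since $\partial_v(\bar v-\bar u)^{-1}=\pi\delta_u$, the pole at $x$ gives \eqref{rep}.
\end{proof}

\subsection{Reduction to contour integrals}

We assign to each chain the level
\[
R_\gamma=\max\{1,\,1/|b_p|\}.
\]
There is one exception. If $P(x_\circ)=0$, the trivial chain gets a constant level $R_*$, larger than all $|a_c|^{\pm1}$ and such that $2\log R_*>V(x_\circ)$. In that case we shrink $\cU$ so that $|u|R_*\le1$. All levels are then uniformly bounded.

Define
\begin{align*}
I_\gamma&=\frac1{2\pi i}\int_{X_\gamma\cap\{|v|=R_\gamma\}}w_\gamma\,\psi\,dv,\\
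J_\gamma&=\frac1{2\pi i}\int_{L_\gamma}\big(\mathbf 1_{|v|<R_\gamma}-\mathbf 1_{|v|<R_{\gamma^-}}\big)\,w_{\gamma^-}\,\psi\,dv,\\
K_\gamma&=\frac1\pi\int_{X_\gamma\cap\{|v|>R_\gamma\}}w_\gamma\,\bar f\,e^{-N|v|^2}dA(v),
\end{align*}
with $J_\gamma=0$ for the trivial chain. Then
\begin{equation}\label{IJK}
\overline{f(x)}=Ne^{N|u|^2}\sum_\gamma\big(I_\gamma+J_\gamma+K_\gamma\big).
\end{equation}
Indeed, write $\bar fe^{-N|v|^2}=\partial_{\bar v}\psi$ in \eqref{rep} and apply Stokes' theorem on $X_\gamma\cap\{|v|<R_\gamma\}$, cut along $L_\gamma$. The apex contributes nothing, since $w_\gamma\,dv=O(1)\,d\eta$ there. Each contour $L_\gamma$ occurs twice: as the jump contour of $w_\gamma$, below the level $R_\gamma$, and with the opposite orientation as part of the boundary of $X_{\gamma^-}$, below the level $R_{\gamma^-}$. By \eqref{jump}, these two contributions add up to $J_\gamma$.

\section{Asymptotic analysis}\label{sec4}

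\subsection{Inequalities for the cost}

For real $\beta$ put $\Psi_\beta(\rho)=(\rho-\beta)^2-\phi(\rho)$. Then
\begin{equation}\label{Psi}
\Psi_\beta'(\rho)=2(1/\rho-\beta),\qquad\Psi_\beta(1)=(1-\beta)^2,\qquad\Psi_\beta(1/\beta)=\phi(\beta)\quad(\beta>0).
\end{equation}
In this subsection $x\in D^\circ$ need not be regular. For a non-trivial chain we keep the notation $a,b,d,v_t$ and put
\[
\alpha=|a|,\quad\beta=|b|,\quad\rho=|v_t|,\qquad Q_\gamma(t)=\Lambda(\gamma^-)+(d+t)^2-\phi(\rho).
\]

\begin{lemma}\label{lemcost}
Let $\gamma$ be a non-trivial chain from $x$.
\begin{itemize}
\item[\rm(a)] If $\gamma$ contains an outer point, then $\Lambda(\gamma)>V(x)$.
\item[\rm(b)] If all points of $\gamma$ are inner and $\rho$ lies between $1/\alpha$ and $1/\beta$, then
\[
Q_\gamma(t)\ge\Lambda(\gamma^-)+\Psi_{\alpha-d}\big(1/\max\{\alpha,\beta\}\big)>V(x).
\]
\item[\rm(c)] If only the last point of $\gamma$ is outer, then $\rho$ is strictly increasing in $t$, and $Q_\gamma'(t)\ge2(1/\rho-\beta)$.
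\end{itemize}
\end{lemma}

\begin{proof}
(a) After truncating $\gamma$, we may assume that only its last point is outer. If $\alpha\beta\le1$, then $V(x)\le\Lambda(\gamma)-\phi(\alpha)<\Lambda(\gamma)$. Otherwise $d^2>(1/\beta-\beta)^2>\phi(\beta)$, so $\Lambda(\gamma)>S(\gamma^-)$.

(b) Since $t\ge\rho-\alpha>0$, we have $(d+t)^2-\phi(\rho)\ge\Psi_{\alpha-d}(\rho)$. As $\alpha-d\le\min\{\alpha,\beta\}$, the function $\Psi_{\alpha-d}$ increases between $1/\alpha$ and $1/\beta$. This gives the first inequality.

If $\alpha\ge\beta$, then $\Psi_{\alpha-d}(1/\alpha)>d^2+\Psi_\alpha(1/\alpha)=d^2+\phi(\alpha)$, so the middle expression exceeds $S(\gamma)$. If $\alpha<\beta$, then $\Psi_{\alpha-d}(1/\beta)>\Psi_\beta(1/\beta)=\phi(\beta)$, so it exceeds $S(\gamma^-)$.

(c) Since $\alpha>\beta$, we have $0<\rho'(t)\le1$. Also $\rho>1$ and $d+t\ge\rho-\beta$. Hence $Q_\gamma'\ge2(\rho-\beta)-2(\rho-1/\rho)$.
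\end{proof}

\begin{lemma}\label{lemopt}
Let $\gamma$ be optimal at $x\in D^\circ\setminus\cS$. If $\gamma$ is trivial, then $x^*$ is defined. Otherwise the first segment of $\gamma$ has no critical point in its interior, and $|b_{p-1}b_p|<1$.
\end{lemma}

\begin{proof}
Suppose $\gamma$ is trivial, so that $\beta:=|P(x)|>0$. Assume that the segment defining $x^*$ meets a critical point $c$, and put $\alpha=|a_c|\in(\beta,1/\beta]$. If $c$ is inner, then
\[
\phi(\beta)>\Psi_\beta(1/\alpha)>(\alpha-\beta)^2+\phi(\alpha).
\]
If $c$ is outer, then $\alpha<1/\beta$ because $x\notin\cS$, and so $\phi(\beta)>\Psi_\beta(\alpha)$. In both cases $(x,c)$ is cheaper than $\gamma$, a contradiction.

Suppose next that the first segment of $\gamma$ passes through a critical point $c$. If $c$ is inner and $|a_cb_1|\le1$, inserting $c$ gives a cheaper admissible chain. This covers the case in which $x_1$ is inner. In the remaining cases $x_1$ is outer, $\gamma=(x,x_1)$, and $S(\gamma)=Q_{(x,c)}(t)$ for some $t>0$ with $\rho=|b_1|\le1/|b_0|$. If $c$ is inner, then $\rho>1/|a_c|$ and Lemma~\ref{lemcost}(b) gives $S(\gamma)>V(x)$. If $c$ is outer, Lemma~\ref{lemcost}(c) shows that $(x,c)$ is admissible and cheaper.

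Finally, suppose that $x_p$ is outer and $\alpha\beta=1$. Then $d^2-\phi(\alpha)\ge\Psi_\beta(\alpha)=\phi(\beta)$. Comparison with $\gamma^-$ forces equality, that is, $b=1/\bar a$. For $p=1$ this contradicts $x\notin\cS$, and for $p\ge2$ it contradicts (A).
\end{proof}

By Lemma~\ref{lemopt}, the chains that are optimal at $x_\circ$ remain admissible chains for $x$ near $x_\circ$. In the other direction, a limit of segments of length at least $d_0$ is a segment. So, given $p_0$, we may shrink $\cU$ until every chain with at most $p_0$ steps from a point of $\cU$ remains a chain when its initial point is replaced by $x_\circ$. In particular, on a small $\cU$ the function $V$ is the least of the costs of the chains that are optimal at $x_\circ$.

\subsection{The error terms}

We say that a term $Z$ of the sum in \eqref{IJK} has \emph{rate} $\mathsf r$ if
\[
Ne^{N|u|^2}|Z|\le C^{p+1}N^2\exp\tfrac N2\big(|u|^2-1-\mathsf r\big).
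\]
We use \eqref{mod}, \eqref{Bbound} and the bound $|\psi|\le CNe^{-N}|v|^{-N}$. For $K_\gamma$ we use the Cauchy--Schwarz inequality and $h_n=O(e^{-N})$. This gives the following rates:
\[
I_\gamma:\ \Lambda(\gamma)+\Psi_{|b_p|}(R_\gamma),\qquad
J_\gamma:\ \inf_tQ_\gamma(t),\qquad
K_\gamma:\ \Lambda(\gamma)+(R_\gamma-|b_p|)_+^2 .
\]
The infimum is over those $t$ for which $\rho$ lies between $R_{\gamma^-}$ and $R_\gamma$.

By \eqref{Psi}, the rates of $I_\gamma$ and $K_\gamma$ are at least $\Lambda(\gamma)$. The rate of $J_\gamma$ is at least $\Lambda(\gamma^-)$. Indeed, if $J_\gamma\ne0$, then $\mu=\min\{\alpha,\beta\}<1$ and $1\le\rho\le1/\mu$, so that $(d+t)^2-\phi(\rho)\ge\Psi_\mu(\rho)\ge0$. Hence, if $p_0$ is large, the chains with more than $p_0$ steps contribute in total
$O\big(\exp\frac N2(|u|^2-2-V(x_\circ))\big)$.

We call one of the finitely many remaining terms \emph{negligible} if its rate is bounded below by a continuous function of $x$ that exceeds $V(x_\circ)$ at $x_\circ$. On a small $\cU$, such a term is exponentially smaller than the error terms in \eqref{strong}. We go through the cases.
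\begin{itemize}
\item If $\gamma$ contains an outer point, then $I_\gamma$ and $K_\gamma$ are negligible by Lemma~\ref{lemcost}(a). So is $J_\gamma$ if $\gamma^-$ contains an outer point.
\item Suppose all points of $\gamma$ are inner. Then $J_\gamma$ is negligible by Lemma~\ref{lemcost}(b). The rate of $I_\gamma$ is $S(\gamma)$ and that of $K_\gamma$ is $S(\gamma)+\phi(R_\gamma)$. So $K_\gamma$ is negligible, and $I_\gamma$ is negligible unless $\gamma$ is optimal at $x_\circ$. In the exceptional case $R_\gamma=R_*$, both rates are instead at least $\Psi_{|u|}(R_*)$. Both terms are then negligible, since $\Psi_0(R_*)=1+2\log R_*$.
\item Suppose only the last point of $\gamma$ is outer. If $\alpha\beta>1$ at $x_\circ$, then $J_\gamma=0$ near $x_\circ$. Otherwise $\gamma$ is admissible at $x_\circ$, and by Lemma~\ref{lemcost}(c) the rate of $J_\gamma$ is at least $Q_\gamma(0)=\Lambda(\gamma)-\phi(\alpha)$. So $J_\gamma$ is negligible unless $\gamma$ is optimal at $x_\circ$.
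\end{itemize}
Exactly one term survives for each optimal chain: $I_\gamma$ if its last point is inner, and $J_\gamma$ if its last point is outer.

\subsection{The leading terms}

The surviving integrals run over compact subsets of $\Omega\setminus\{\infty\}$, where $\psi=\tau_Nv^{-N}(H+O(N^{-1}))$. For $a\ne0$,
\begin{equation}\label{circle}
\frac{N\tau_N}{2\pi i}\oint_{|v|=1/|a|}e^{N\bar av}v^{-N}dv=\frac{\bar a^{N-1}}{sE}.
\end{equation}
The modulus of the integrand has its only maximum at the non-degenerate saddle point $v=1/\bar a$, and its integral has the same order as \eqref{circle}. Inserting a bounded factor $g$ that is analytic near the saddle point multiplies \eqref{circle} by $g(1/\bar a)+O(N^{-1})$. An arbitrary bounded factor $g$ multiplies it by $O(\sup|g|)$.

\medskip\noindent{\bf The trivial chain.}
By Lemma~\ref{lemopt}, a neighbourhood of the saddle point $x^*$, of size independent of $x\in\cU$, lies in $X_\gamma$. Hence
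\begin{equation}\label{main0}
Ne^{N|u|^2}I_\gamma=\frac{\bar u^{N-1}}{sE}\big(H(x^*)+O(N^{-1})\big).
\end{equation}

\noindent{\bf Chains ending at an inner critical point.}
The contour of $I_\gamma$ covers the circle $|v|=1/|a|$ exactly $m$ times. The saddle points are the reflections $c^*$, which by (A) lie off the slits. By \eqref{Bexp} and the definition of $\sigma_{c,q}$,
\begin{multline}\label{main1}
NI_\gamma=-\frac{\kappa_\gamma\,e^{-N|a|^2}\,\bar a^{N-1}}{sE}\,B_{\gamma^-}(c)\\
\times\Big(\sum_{q=1}^{m-1}\frac{\sigma_{c,q}\big(N^{1/m}\overline{\eta_c(x_{p-1})}\big)^{-m-q}}{m\,\Gamma(-q/m)}+O(N^{-2})\Big).
\end{multline}

\noindent{\bf Chains ending at an outer critical point.}
Here $R_\gamma=1<\alpha<R_{\gamma^-}$ by Lemma~\ref{lemopt}, and
\[
J_\gamma=-\frac{\kappa_\gamma\tau_N}{2\pi i\,a^N}\int_{L_\gamma\cap\{|v|<R_{\gamma^-}\}}
e^{N\bar b(v-a)}\Big(\frac va\Big)^{-N}B_{\gamma^-}\,\big(H+O(N^{-1})\big)\,dv .
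\]
By Lemma~\ref{lemcost}(c), the product of the first two factors is $O(e^{-\delta Nt})$ at $v_t$, for some $\delta>0$. For small $t$ this product equals $\exp\big(N(\bar b-1/a)(v-a)+O(Nt^2)\big)$. Moreover,
\[
B_{\gamma^-}=B_{\gamma^-}(c)(1+O(t)),\qquad H=H(c)+\sum_{q=1}^{m-1}\sigma_{c,q}\eta^q+O(t).
\]
We have
\[
\Re\big[(b-1/\bar a)(\bar b-\bar a)\big]\ge(1-\alpha\beta)(1-\beta/\alpha)>0 .
\]
So \eqref{hankel} applies with
\[
\zeta=\eta_c(x_{p-1})\Big(\frac{b-1/\bar a}{b-a}\Big)^{1/m}.
\]
Each of the errors $O(t)$, $O(Nt^2)$ and $O(N^{-1})$ integrates to $O(N^{-2})$. We obtain
\begin{equation}\label{main2}
NJ_\gamma=-\frac{\kappa_\gamma N\tau_N}{a^N}\,B_{\gamma^-}(c)
\Big(\sum_{q=1}^{m-1}\frac{\sigma_{c,q}\,(N^{1/m}\bar\zeta)^{-m-q}}{\Gamma(-q/m)}+O(N^{-2})\Big).
\end{equation}

\subsection{Proof of Theorem~\ref{thmstrong}}

If $c$ is active, the term $q=q_c$ in \eqref{main1} or \eqref{main2} has order $N^{-1-q_c/m}$. It dominates the bracket, with relative error $O(N^{-1/m})$. Insert \eqref{main0}--\eqref{main2} in \eqref{IJK}, take complex conjugates and multiply by $P'(x)$. Then use \eqref{Bprod}, the symmetry $\overline{\cD^1_c(y,y')}=\cD^1_c(y',y)$, and the identities
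\[
e^{N|u|^2}\,\overline{\kappa_\gamma}=e^{N|a|^2}\prod_{i=1}^pe^{N\bar b_i(b_{i-1}-b_i)},\qquad
N\tau_N=\frac{\sqrt{2\pi N}\,e^{-N}}{sE}\big(1+O(N^{-1})\big).
\]
This gives \eqref{strong} for regular $x\in\cU$, with uniform constants. Regular points are dense, so part (2) follows by continuity.

We turn to part (1). The formula for $h_n$ is in Proposition~\ref{propL2}. A non-trivial admissible chain ending at $c$ costs at least $\phi(|a_c|)$ if $c$ is inner. If $c$ is outer, it costs at least $\Psi_\beta(\alpha)\ge(1-\beta)^2\ge(1-1/|a_c|)^2$. So near $\partial D$ only the trivial chain is optimal.

For small $\delta$, part (2) therefore gives $p_nP^{1-N}-F=O(N^{-1})$ on $\{|P|=1-\delta\}$. The function $(p_nP^{1-N}-F)(\lb-z)^{-s-l}$ is analytic outside this level set, including at infinity. The maximum principle completes the proof. \hfill{\bf Q.E.D.}

\section{Proofs of Theorem~\ref{thmzeros} and Proposition~\ref{propgen}}\label{sec5}

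\begin{proof}[Proof of Theorem~\ref{thmzeros}]
Let $l=s-1$ and $\deg g<n$. The sum of $g/P'$ over the fibre $P^{-1}(v)$ equals $\frac1{2\pi i}\oint g\,d\lb/(P-v)$, taken over a large circle. This is a polynomial in $v$ of degree less than $N$, hence orthogonal to $v^N$ for the Gaussian weight. Therefore $\langle g,P'P^N\rangle=0$.

Now let $l\le s-2$. Near $x_\circ\in D^\circ\setminus\cS$, the function $U$ is the maximum of the harmonic functions
\[
U_\gamma=\tfrac12\big(|u|^2-1-S(\gamma)\big),
\]
where $\gamma$ runs over the chains optimal at $x_\circ$. For the trivial chain $U_\gamma=\log|u|$. For the others $U_\gamma=\Re(\bar b_1u)+\mathrm{const}$, with finitely many possible constants.

The tail of an optimal chain from an inner point $x_1$ is optimal at $x_1$. By (B), distinct non-trivial optimal chains therefore have distinct points $x_1$, and so the functions $U_\gamma$ are distinct. It follows that $P(\cC)$ lies in finitely many curves of the stated form, and that $\cC$ has zero area. By the maximum principle, $U$ is harmonic near $x_\circ$ if and only if $x_\circ$ has only one optimal chain.

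The functions $F$ and $H$ have finitely many zeros in $\overline\Omega$. By \eqref{F}, $F$ also has finitely many zeros in $D$. By Theorem~\ref{thmstrong}, the zeros of $p_n$ are bounded, and
\[
\frac1n\log|p_n|\longrightarrow\frac Us
\]
locally uniformly off $\cC$, $\cS$ and the zeros of $F$. In particular, the zeros of $p_n$ accumulate nowhere else.

Along a weak-star convergent subsequence of $\nu(p_n)$, the logarithmic potentials converge in $L^1_{\rm loc}$. So the potential of every limit measure equals $U/s$ almost everywhere, and the limit is $\nu$. As $U$ is bounded near $\cS$, the measure $\nu$ has no atoms there. Hence its support is $\cC$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propgen}]
If $D$ is connected, Lemma~\ref{lemH} gives $H=P^{-r/s}$. This function is not constant on any fibre of $P$ in $\Omega\setminus\{\infty\}$, and it is injective on these fibres if $\gcd(r,s)=1$. This proves (ii).

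In (i), conditions (A) and (B) are immediate, and by a rotation we may take $t>0$. For $t<1$ the reflections of $0$ form a whole fibre, so $0$ is active. For $t>1$, put $q=s-r$ and consider
\[
H=\frac{\lb^q}{P}\Big(1+\frac1{tP}\Big)^{-q/s},\qquad
\tilde H=t^{2q/s}\,\frac{P}{\lb^q}\Big(1+\frac1{tP}\Big)^{q/s}.
\]
On $\partial D$ we have $|\lb|^s=t\,|1+1/(tP)|$, so $|H|^2=t^{2q/s}$ and $\bar H=\tilde H$. By Lemma~\ref{lemH}, $H$ is the minimiser. Thus $0$ is active, with $q_0=q$.

\medskip
We prove (iii). All the conditions are invariant under translation of $\lb$, so we consider polynomials without the term $\lb^{s-1}$. Those with simple critical points form an open set of full measure. On this set the critical values are local holomorphic coordinates, because a variation $\delta P$, which has degree at most $s-2$, changes $a_c$ by $\delta P(c)$. In these coordinates
\begin{equation}\label{vf}
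\frac{\partial_{a_c}P}{P'}=\frac1{P''(c)(\lb-c)} .
\end{equation}
Condition (A) fails only on proper real analytic subsets. The same is true of (B). Indeed, optimal chains have no loops. Two different chains without loops from the same critical point have different sets of edges, so their costs contain different mixed terms $\Re(\bar a_ca_{c'})$.

It remains to show that, where (A) holds, each $\sigma_{c,1}$ is real analytic in $P$ and vanishes on no open set.

\emph{Analyticity.} For $P$ near $P_0$, let $\iota$ be the map defined near $\{|P_0|=1\}$, close to the identity, with $P\circ\iota=P_0$. It identifies $L^2(\partial D,\omega)$ with a fixed Hilbert space. Let $\Pi$ be the Cauchy projection onto the functions in $H^2(\Omega)$ that vanish at infinity. It depends holomorphically on $P$, since its kernel changes by a multiple of the holomorphic function
\[
\frac{\iota'(\lb')}{\iota(\lb)-\iota(\lb')}-\frac1{\lb-\lb'} .
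\]
Keep $z\in D^\circ$ fixed. The idempotent $\Pi_r=(\lb-z)^{-r}\Pi(\lb-z)^r$ has range $\{g\in H^2(\Omega):g=O(\lb^{-r-1})\}$. The orthogonal projection onto this range is $\Pi_r(1+\Pi_r-\Pi_r^*)^{-1}$, by the Kerzman--Stein identity \cite{KeSt}. The function $H$ is $(\lb-z)^{-r}$ minus its orthogonal projection, so its boundary values are real analytic in $P$. By Cauchy's formula and reflection, $H$ and $P'\tilde H$ are real analytic in $P$ in $\Omega$ and across $\partial D$. Hence so is $\sigma_{c,1}$.

\emph{Distinct branches.} Two different local branches $\lb_1,\lb_2$ of $P^{-1}$ in $|v|>1$ cannot satisfy $H\circ\lb_1\equiv H\circ\lb_2$. To see this, continue them to infinity. There $\lb_1/\lb_2$ tends to an $s$-th root of unity $\varpi\ne1$, and $H\sim\lb^{-r}$ would give $\varpi^r=1$. This contradicts $\gcd(r,s)=1$.

Suppose now that $\sigma_{c,1}=0$ on an open set. We vary $a=a_c$ and keep the other critical values fixed.

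\emph{Inner $c$.} The vector field \eqref{vf} is analytic on $\overline\Omega$ and is $O(1/\lb)$ at infinity. Integrating it gives conformal maps between the domains $\Omega$ that preserve $P$ and are tangent to the identity at infinity. So the branches of $H\circ P^{-1}$ do not depend on $a$. The equation $\sigma_{c,1}=0$ says that two of them agree at $v=1/\bar a$. As this holds for an open set of $a$, they coincide, which is impossible.

\emph{Outer $c$.} The equation $\sigma_{c,1}=0$ now says that $H'(c)=0$. Let
\[
\dot H=\partial_aH-H'\,\frac{\partial_aP}{P'}
\]
be the Wirtinger derivative of $H$ with respect to $a$ at fixed $v$. By \eqref{vf} and $H'(c)=0$, it is analytic on $\overline\Omega$, and it is $O(\lb^{-r-1})$ at infinity. On $\partial D$ its complex conjugate is $\partial_{\bar a}(P'\tilde H)/P'$. Therefore
\[
\int_{\partial D}|\dot H|^2d\omega=\frac1{2\pi is}\oint_{\partial D}\dot H\,\partial_{\bar a}(P'\tilde H)\,\frac{d\lb}P=0,
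\]
because the last integrand is analytic in $\Omega$ and is $O(\lb^{-2})$. Thus $\dot H\equiv0$.

Near $c$, write the part of $H$ that is odd in $\eta_c$ as $\sum_{j\ge0}\theta_j(a)(v-a)^{j+1/2}$. If $j$ is the least index with $\theta_j\not\equiv0$, then the coefficient of $(v-a)^{j-1/2}$ in $\dot H$ is $-(j+\frac12)\theta_j\not\equiv0$. So the odd part vanishes identically. The two branches of $H\circ P^{-1}$ that meet at $c$ then coincide, which is again impossible.
\end{proof}

\end{document}
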